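\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Semiclassical limit of pure states]{Probabilistic semiclassical limit of pure states for the Schr\"odinger--Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the semiclassical limit of the Schr\"odinger--Poisson equation on $\R^3$, attractive or repulsive, for a single wave function. Convergence to the Vlasov--Poisson equation has been known since 1993 for mixed states, but the proofs exclude pure states. For every classical datum $|g_0|^2$ with $g_0\in C_c^\infty(\R^6)$, we prove that the associated random pure state converges on any bounded time interval, at rate $h^{1-\eps}$, outside an event of exponentially small probability. The main tool is a stochastic Strichartz estimate, in the spirit of Poiret--Robert--Thomann, which holds simultaneously for a whole ball of time-dependent potentials.

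We also show that some states must be excluded: there are pure states of bounded energy whose Wigner measure is a bounded function and does not solve the Vlasov--Poisson equation.
\end{abstract}
\maketitle

\section{Introduction and results}

\subsection{Introduction}
Let $\Gamma(x)=\pm(4\pi|x|)^{-1}$, with either sign. We are interested in the limit $h\to0$ of
\begin{equation}\label{SP}
ih\partial_t\psi=-\tfrac{h^2}2\Delta\psi+V\psi,\qquad V=\Gamma*|\psi|^2,\qquad \psi(0)=\psi_0,
\end{equation}
on $\R\times\R^3$. This problem is globally well-posed in $H^1$ \cite{GV}. Its expected limit is the Vlasov--Poisson equation
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf-\nabla V_f\cdot\nabla_vf=0,\qquad V_f=\Gamma*\rho_f,\qquad \rho_f=\int f\,dv,
\end{equation}
for which nonnegative data in $C_c^\infty$ give global smooth solutions, compactly supported on bounded time intervals \cite{Pf}. Put
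\[
\Op(a)u(x)=(2\pi)^{-3}\int e^{ix\cdot k}a(x,hk)\widehat u(k)\,dk .
\]
A bounded family $(\psi^h)$ in $L^2$ has \emph{Wigner measure} $f$ if $\la\Op(a)\psi^h,\psi^h\ra\to\int a\,df$ for all $a\in C_c^\infty(\R^6)$.

Lions--Paul \cite{LP} and Markowich--Mauser \cite{MM} derived \eqref{VP} for mixed states, where $|\psi|^2$ is replaced by $\sum\nu_j|\psi_j|^2$ with $(\psi_j)$ orthonormal and $\sum\nu_j=1$. They assume $\sum\nu_j^2\lesssim h^3$, which requires at least $ch^{-3}$ wave functions. The quantitative results of \cite{La,LS,CLS} have similar hypotheses. The case of a pure state, that is \eqref{SP} itself, was left open. Zhang--Zheng--Mauser \cite{ZZM} treated dimension one. In dimension three, the results we know concern monokinetic data $f=\rho(x)\delta(v-u(x))$ before the appearance of caustics \cite{Zh,AC,GP}. Nevertheless, since Widrow--Kaiser \cite{WK}, single wave functions with random phases have been used in astrophysics to simulate general solutions of \eqref{VP}.

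The hypothesis on the $\nu_j$ serves to prevent the density from concentrating. Poiret--Robert--Thomann \cite{PRT}, building on Burq--Lebeau \cite{BL}, showed that randomness has the same effect on a single function. By the Khinchin inequality, the $L^q$ norms of a random series are governed by a spectral function, and this removes the loss in the Sobolev embedding. They used this to solve supercritical Schr\"odinger equations with harmonic potential. Here we apply their idea to the pure state problem.

Let $(e_n)_{n\ge1}$ be an orthonormal basis of eigenfunctions of $H=-h^2\Delta+|x|^2$, with nondecreasing eigenvalues $\lambda_n$. Let $(\zeta_n)$ be independent random variables, either all standard complex Gaussians or all uniform on the unit circle. For $g_0\in C_c^\infty(\R^6)$ we define
\begin{equation}\label{data}
\psi_0^\omega=(2\pi h)^{3/2}\sum_{n\ge1}\zeta_n(\omega)\Op(g_0)e_n .
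\end{equation}
This random function has the following properties.
\begin{itemize}
\item It is almost surely smooth, and is supported in a fixed ball.
\item $\E|\psi_0^\omega(x)|^2=\int|g_0(x,v)|^2dv$.
\item In the Gaussian case its law does not depend on the basis. It is then a continuum version of the states used in \cite{WK}.
\end{itemize}

\subsection{Main results}

\subsubsection{Convergence for random states}

\begin{theo}\label{th1}
Let $g_0\in C_c^\infty(\R^6)$ and let $f$ solve \eqref{VP} with $f(0)=|g_0|^2$. Fix $T>0$, $0<\eps\le1/20$ and $a\in C_c^\infty(\R^6)$. There are $C,h_0>0$ and, for $0<h<h_0$, an event $\Omega_h$ of probability at least $1-\exp(-h^{-3/4})$ with the following property. If $\omega\in\Omega_h$ and $\psi_0\in H^1$ satisfies $\|\psi_0-\psi_0^\omega\|_{L^2}\le h^{1-\eps}$, then the solution of \eqref{SP} obeys
\[
\sup_{0\le t\le T}\Big|\la\Op(a)\psi(t),\psi(t)\ra-\int af(t)\,dxdv\Big|\le Ch^{1-\eps}.
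\]
\end{theo}

By the Borel--Cantelli lemma, along $h=1/j$ the solution with datum $\psi_0^\omega$ almost surely has Wigner measure $f(t)$ for every $t\ge0$. No smallness is assumed, and the rate is within $h^{-\eps}$ of the one obtained for mixed states in \cite{LS}. Rougher classical data are not covered. In particular, the monokinetic problem beyond caustics remains open.

\begin{rema}
If $g_0=\Theta(|x|^2+|v|^2)$ with $\Theta\in C_c^\infty$, the semiclassical functional calculus gives $\|\Theta(H)-\Op(g_0)\|_{HS}\lesssim h^{-1/2}$. The theorem therefore applies to the random Hermite series $(2\pi h)^{3/2}\sum\Theta(\lambda_n)\zeta_ne_n$, which is of the kind studied in \cite{PRT}.
\end{rema}

The difficulty is that $V$ depends on $\omega$, and that a change of size $h$ in $V$ can change $\psi$ completely. We prove the stochastic estimates for all potentials in a ball at once. To do so, we write each propagator as a weighted average of the same family of random unitary operators, and only the weight depends on the potential.

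Besides \cite{PRT}, the proof borrows several ideas. Including the low frequencies of the nonlinear potential in the linear evolution is due to Bringmann \cite{Br} and Deng--Nahmod--Yue \cite{DNY}. They rely on independence between the potential and the data it transports, which we do not have. The comparison with a quantization of $\sqrt f$ is related to \cite{LS,CLS}. Bounding a supremum by a change of measure is the PAC-Bayesian method \cite{Ca}, and averages of random unitary operators are used to represent propagators in quantum simulation \cite{WBC}.

\subsubsection{Failure for exceptional states}
The theorem of Lions--Paul does not extend to all pure states, even if the initial density does not concentrate.

\begin{theo}\label{th2}
For either sign of $\Gamma$ there are $h_n\to0$ and smooth data $\psi_0^n$, supported in a fixed ball, such that:
\begin{enumerate}
\item[(i)] $\|\psi_0^n\|_{L^6}+\|h_n^2\Delta\psi_0^n\|_{L^2}$ is bounded;
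\item[(ii)] for each $t\in[0,2]\setminus\{1\}$, the solutions $\psi^n(t)$ of \eqref{SP} have a Wigner measure $f(t)$, and $f$ is a bounded function with compact support;
\item[(iii)] $f$ is not a distributional solution of \eqref{VP} on $(0,2)$.
\end{enumerate}
\end{theo}

In this example the mass gathers at time $t=1$ into many small clusters, inside which the particles are deflected by a fixed amount.

\subsection{Notations and plan of the paper}
We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$, $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm, and $\la x\ra=(1+|x|^2)^{1/2}$. In Sections \ref{s2} and \ref{s3}, $h$ is small and constants depend only on $g_0,T,\eps,a$. We set
\[
\kappa=\tfrac32\eps,\qquad K=h^{-1+2\eps},\qquad p=h^{-1+2\kappa},\qquad
\frac3r=\frac12-\kappa,\qquad \frac1\ell=\frac12-\frac1r .
\]
Thus $r>6$, $3/\ell=1+\kappa$, and
\begin{equation}\label{num}
\sqrt p\,h^{3/r}=1,\qquad \sqrt p\,h^{3/2}=h^{1+\kappa}.
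\end{equation}
We let $S=\chi_0(D/K)$, where $\chi_0$ is smooth, radial, equal to $1$ on $|k|\le1$ and supported in $|k|\le2$.

Section \ref{s2} contains the stochastic estimates. Theorem \ref{th1} is proved in Section \ref{s3} and Theorem \ref{th2} in Section \ref{s4}.

\section{Stochastic Strichartz estimates, uniform in the potential}\label{s2}

Let $g(t)$ be the function $g_0$ transported by the characteristics of \eqref{VP}, so that $f=|g|^2$. Choose $R$ such that $g(t)$ is supported in $\{|x|,|v|\le R\}$ for $0\le t\le T$, and $\chi\in C_c^\infty$ equal to $1$ on $|v|\le R+1$. Put
\[
G(t)=(2\p h)^{3/2}\Op(g(t)),\qquad M=(2\pi h)^{3/2}\la x\ra^{-4}\chi(hD).
\]
Let $\Pi$ be the projector on the eigenfunctions $e_1,\dots,e_L$ with $\lambda_n\le h^{-20}$, and let $\xi=\sum_{n\le L}\zeta_ne_n$.

Let $\cE$ be the Hilbert space of real functions $W$ with $\widehat W\in L^1$ and
\[
\|W\|_\cE^2=c\int|k|^2\la k\ra^{1+\eps/2}|\widehat W(k)|^2dk<\infty .
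\]
The inverse of the weight is integrable, so evaluation at a point is continuous on $\cE$. By translation invariance its norm does not depend on the point. We choose $c$ so that this norm is $1$. Every orthonormal basis $(W_l)$ of $\cE$ then satisfies
\begin{equation}\label{one}
\sum_lW_l(x)^2=1\qquad\text{for all }x .
\end{equation}
Let $\W$ be the set of $W\in C([0,T];\cE)$ with spatial spectrum in $\{|k|\le2K\}$ and
\[
\sup_t\|W(t)\|_\cE\le h\sqrt p=h^{1/2+\kappa}.
\]
Denote by $U_W(t,s)$ the unitary propagator of
\begin{equation}\label{lin}
ih\partial_ty=\big(-\tfrac{h^2}2\Delta+SV_f+W\big)y,
\end{equation}
and put $U_W(t)=U_W(t,0)$. We measure real or complex densities with the seminorms
\[
N_1(\varrho)=\|S\Gamma*\varrho\|_\cE,\qquad
N_2(\varrho)=\|\nabla S\Gamma*\varrho\|_3+h^{-1}\|(1-S)\Gamma*\varrho\|_\ell .
\]

\begin{prop}\label{main}
With probability at least $1-\exp(-h^{-3/4})$, we have $\|\psi_0^\omega-G(0)\xi\|_2\le h$ and the following bounds hold for all $W\in\W$ and $t\in[0,T]$, where $y=U_W(t)\xi$ and $z=G(t)y$:
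\begin{gather}
\|My\|_2+\|My\|_r\le C,\label{e1}\\
N_1(|z|^2-\rho_f)\le Ch^{1/2+7\eps/4},\qquad N_2(|z|^2-\rho_f)\le Ch^{1-\eps},\label{e2}\\
\Big|\la\Op(a)z,z\ra-\int af(t)\Big|\le Ch.\label{e3}
\end{gather}
\end{prop}

\subsection{Deterministic estimates}
We begin with the spectral functions of the operators involved.

\begin{lemm}\label{spec}
Let $U$ be unitary on $L^2$. Then
\[
\sum_{n\ge1}|G(t)Ue_n(x)|^2=\rho_f(t,x),\qquad \sum_{n\ge1}|MUe_n(x)|^2\lesssim\la x\ra^{-8}.
\]
For $2\le q\le r$, the operators $G(t)$ and $M$ have norm $O(h^{3/q})$ from $L^2$ to $L^q$. For $W\in\W$,
\begin{equation}\label{tail}
\|G(t)U_W(t)(1-\Pi)\|_{HS}\lesssim h^9 .
\end{equation}
\end{lemm}

\begin{proof}
The kernel of $\Op(g)$ is
\begin{equation}\label{ker}
k_g(x,x')=h^{-3}\check g\Big(x,\frac{x-x'}h\Big),\qquad \check g(x,s)=(2\pi)^{-3}\int e^{is\cdot v}g(x,v)\,dv .
\end{equation}
The function $\check g$ is Schwartz and vanishes for $|x|>R$. The first identity follows from the Parseval and Plancherel formulas, and the operator bound from Young's inequality. The same applies to $M$.

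By Bernstein's inequality, $\|\nabla(SV_f+W)\|_\infty\lesssim1+Kh^{1/2+\kappa}\lesssim h^{-1/2}$. Commuting $x$ and $h\nabla$ with \eqref{lin} therefore gives
\[
\|H^{1/2}U_W(t)^*u\|_2\lesssim h^{-1/2}\big(\|H^{1/2}u\|_2+\|u\|_2\big).
\]
By \eqref{ker}, $G^*$ and $H^{1/2}G^*$ have bounded Hilbert--Schmidt norms. Since $\|(1-\Pi)H^{-1/2}\|\le h^{10}$, we obtain \eqref{tail}.
\end{proof}

\begin{lemm}\label{norms}
For $\varrho\in L^1$,
\begin{equation}\label{n1}
N_1(\varrho)\lesssim h^{-1+7\eps/4}\|\varrho\|_1,\qquad N_2(\varrho)\lesssim h^{-1+5\eps/4}\|\varrho\|_1 .
\end{equation}
If $u$ is supported in $\{|x|\le R\}$, then
\begin{equation}\label{n2}
N_1(uw)+N_2(uw)\lesssim\|u\|_r\|w\|_2 .
\end{equation}
\end{lemm}

\begin{proof}
We use the elementary bounds
\begin{gather}
\Big(\int_{|k|\le2K}|k|^{-2}\la k\ra^{1+\eps/2}dk\Big)^{1/2}\lesssim K^{1+\eps/4}\le h^{-1+7\eps/4},\label{k1}\\
|\nabla S\Gamma(x)|\lesssim\min(K^2,|x|^{-2}),\qquad |(1-S)\Gamma(x)|\lesssim|x|^{-1}\la Kx\ra^{-10}.\label{k2}
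\end{gather}
In particular $\|\nabla S\Gamma\|_3\lesssim K$, and $\|(1-S)\Gamma\|_m\lesssim K^{1-3/m}$ for $1\le m<3$. Since $K^{1-3/\ell}=K^{-\kappa}\le h^{5\eps/4}$, this gives \eqref{n1}.

Now let $\varrho=uw$. Then $\|\varrho\|_1+\|\varrho\|_{\ell'}\lesssim\|u\|_r\|w\|_2$, where $1/\ell'=1/2+1/r<2/3$. The embedding $L^{\ell'}\subset H^{-1/2+\kappa}$ controls $N_1$, because $\kappa\ge\eps/4$. The first term of $N_2$ is $O(\|\varrho\|_{3/2})$ by the Hardy--Littlewood--Sobolev inequality. For the second, Young's inequality with $1/m=1-2/r$ gives the bound $Ch^{-1}K^{-1-2\kappa}\|\varrho\|_{\ell'}$. Finally $K^{-1-2\kappa}=h^{(1-2\eps)(1+3\eps)}\le h$.
\end{proof}

\subsection{Removing the supremum over the potential}
Let $A$ be a bounded linear map on $L^2$, and $B$ a bounded sesquilinear map on $L^2\times L^2$, both with values in a Banach space. For unitary operators $U,U'$, set
\[
B^\circ(U,U')=B(U\xi,U'\xi)-\sum_{n\le L}B(Ue_n,U'e_n).
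\]

\begin{lemm}\label{sup}
Fix $t\in[0,T]$. Then
\begin{align*}
\Big\|\sup_{W\in\W}\|AU_W(t)\xi\|\Big\|_{L^p_\omega}&\le e^{3T}\sup_U\|AU\xi\|_{L^p_\omega},\\
\Big\|\sup_{W\in\W}\|B^\circ(U_W(t),U_W(t))\|\Big\|_{L^p_\omega}&\le e^{3T}\sup_{U,U'}\|B^\circ(U,U')\|_{L^p_\omega},
\end{align*}
where $U,U'$ range over deterministic unitary operators.
\end{lemm}

\begin{proof}
For $m\ge1$, let $\tau=t/m$ and $t_j=j\tau$. Define
\[
U^m_W=\prod_{j=0}^{m-1}U_0(t_{j+1},t_j)\,e^{-i\tau W(t_j)/h},
\]
with later times to the left. In the interaction picture this is a product approximation for a bounded, strongly continuous generator. Hence $U_W^m\to U_W(t)$ strongly as $m\to\infty$, for each $W$.

On an auxiliary probability space, with expectation $\E'$, take independent real standard Gaussians $\beta_{j,l}$. Put
\[
\Phi_j=\sum_l\beta_{j,l}W_l,\qquad \mathcal U=\prod_{j=0}^{m-1}U_0(t_{j+1},t_j)\,e^{-i\sqrt\tau\,\Phi_j}.
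\]
The series converge in $L^2_{\rm loc}$, and $\mathcal U$ is a random unitary operator which does not depend on $W$. By \eqref{one}, $\Phi_j(x)$ is a standard Gaussian for every $x$. Thus $\E'e^{-i\sqrt\tau\Phi_j}=e^{-\tau/2}\,\mathrm{Id}$.

Let $\theta=(\theta_{j,l})$ be the coordinates of the functions $\sqrt\tau\,W(t_j)/h$ in the basis $(W_l)$. Then $|\theta|^2\le Tp$. The density $D_W=\exp(\theta\cdot\beta-|\theta|^2/2)$ shifts $\Phi_j$ by $\sqrt\tau\,W(t_j)/h$. By independence of the $\Phi_j$,
\begin{equation}\label{rep}
U_W^m=e^{t/2}\,\E'[D_W\,\mathcal U].
\end{equation}
Moreover, if $p'$ is the exponent conjugate to $p$,
\[
(\E'D_W^{p'})^{1/p'}=\exp\Big(\frac{|\theta|^2}{2(p-1)}\Big)\le e^T .
\]
H\"older's inequality now gives, for every $\omega$,
\[
\sup_{W\in\W}\|AU_W^m\xi\|\le e^{3T/2}\big(\E'\|A\,\mathcal U\xi\|^p\big)^{1/p}.
\]
Take the $L^p_\omega$ norm, apply Fubini's theorem, and let $m\to\infty$ using Fatou's lemma. This proves the first inequality.

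For the second, note that $B^\circ$ is sesquilinear in $(U,U')$. Insert \eqref{rep} in each argument, with two independent copies of $(D_W,\mathcal U)$. The same argument applies, and the constant is squared.
\end{proof}

For fixed $U,U'$ we rely on classical inequalities. Below, $\gamma,\gamma'$ are independent standard complex Gaussian vectors in the range of $\Pi$, and $B(\gamma,\cdot)$ is measured in operator norm.

\begin{lemm}\label{gauss}
For $q\ge2$ we have $\|A\xi\|_{L^q_\omega}\lesssim\E\|A\gamma\|+\sqrt q\|A\|$, and
\begin{align*}
\|B(\xi,\xi)-\E B(\xi,\xi)\|_{L^q_\omega}&\lesssim\|B(\gamma,\gamma')\|_{L^q_\omega}\\
&\lesssim\E\|B(\gamma,\gamma')\|+\sqrt q\,\E\big(\|B(\gamma,\cdot)\|+\|B(\cdot,\gamma')\|\big)+q\|B\|,
\end{align*}
with absolute constants.
\end{lemm}

\begin{proof}
Assume first that $\xi=\gamma$. The bound on $A\gamma$ is Gaussian concentration \cite{Le}. Applying it in $\gamma'$ and then in $\gamma$ gives the last inequality. By Jensen's inequality, the centred quantity is bounded in $L^q_\omega$ by $B(\gamma,\gamma)-B(\gamma',\gamma')$. Replacing $\gamma,\gamma'$ by $(\gamma\pm\gamma')/\sqrt2$ shows that this has the law of $B(\gamma,\gamma')+B(\gamma',\gamma)$.

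For random phases, take $\zeta_n=\gamma_n/|\gamma_n|$ and $c_0=\E|\gamma_1|$. Given the phases, $A\gamma$ and $B(\gamma,\gamma)-\E B(\gamma,\gamma)$ have conditional expectations $c_0A\xi$ and $c_0^2(B(\xi,\xi)-\E B(\xi,\xi))$. We conclude by Jensen's inequality.
\end{proof}

In the scalar case the lemma contains the Khinchin inequality: for fixed $q$, the $L^q_\omega$ norms of $A\gamma$ and $B(\gamma,\gamma')$ are controlled by their $L^2_\omega$ norms.

\subsection{Proof of Proposition \ref{main}}
We first fix $t$ and bound the $L^p_\omega$ norms of the suprema over $W$. By Lemma \ref{sup}, it suffices to consider deterministic unitary operators $U,U'$.

$\bullet$ \emph{The bound \eqref{e1}.} Let $q\in\{2,r\}$. The Khinchin inequality and Lemma \ref{spec} give $\E\|MU\gamma\|_q\lesssim\|\la x\ra^{-4}\|_q\lesssim1$. The other term in Lemma \ref{gauss} is $O(\sqrt p\,h^{3/q})=O(1)$, by \eqref{num}. In the same way, $\E\|GU\gamma\|_q\lesssim1$.

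$\bullet$ \emph{The bounds \eqref{e2}.} Take $B(u,u')=Gu\,\overline{Gu'}$, measured with $N_1$ or $N_2$, and apply Lemma \ref{gauss} to $B(U\cdot,U'\cdot)$. By \eqref{n2}, Lemma \ref{spec} and \eqref{num}, the terms containing operator norms contribute
\[
O\big(\sqrt p\,h^{3/2}+p\,h^{3/r}h^{3/2}\big)=O(h^{1+\kappa}).
\]
It remains to estimate $\E N_j(\varrho)$ for $\varrho=GU\gamma\,\overline{GU'\gamma'}$. For any $\varphi\in L^2_{\rm loc}$,
\[
\E\Big|\int\varphi\varrho\Big|^2\le\|G^*\varphi G\|_{HS}^2\le\|G\|^2\|\varphi G\|_{HS}^2\lesssim h^3\int|\varphi|^2\rho_f .
\]
Taking $\varphi=e^{-ik\cdot x}$ and using \eqref{k1}, we get $\E N_1(\varrho)\lesssim h^{1/2+7\eps/4}$. Taking translates of the kernels in \eqref{k2}, we get
\[
\E|\nabla S\Gamma*\varrho(x)|^2\lesssim h^3K\la x\ra^{-4},\qquad
\E|(1-S)\Gamma*\varrho(x)|^2\lesssim h^3K^{-1}\la x\ra^{-4}.
\]
The Khinchin inequality then yields
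\[
\E N_2(\varrho)\lesssim h^{3/2}K^{1/2}+h^{1/2}K^{-1/2}\lesssim h^{1-\eps}.
\]
Finally, the centring term $\sum_{n\le L}|GU_We_n|^2$ differs from $\rho_f$ by $O(h^{18})$ in $L^1$, by Lemma \ref{spec}. This is negligible by \eqref{n1}.

$\bullet$ \emph{The bound \eqref{e3}.} Take $B(u,u')=\la\Op(a)Gu,Gu'\ra$. The operator $G^*\Op(a)G$ has Hilbert--Schmidt norm $O(h^{3/2})$ and operator norm $O(h^3)$. So Lemma \ref{gauss} gives $O(\sqrt p\,h^{3/2}+ph^3)=O(h^{1+\kappa})$. By \eqref{tail}, the centring term is $\operatorname{tr}(G^*\Op(a)G)+O(h^{18})$. Now $\Op(a)\Op(g)=\Op(b)$, with $b=ag+O(h)$ in the Schwartz class. The trace therefore equals $\int b\bar g=\int af+O(h)$.

$\bullet$ \emph{Conclusion.} By Markov's inequality, for fixed $t$ the bounds \eqref{e1}--\eqref{e3} hold for all $W$ outside an event of probability $O(e^{-p})$. Outside a similar event we have $\|\xi\|_2\le h^{-C}$, since $L$ is at most a power of $1/h$. We also have $\|\psi_0^\omega-G(0)\xi\|_2\lesssim\sqrt p\,h^9$, by the Khinchin inequality and \eqref{tail} at $t=0$.

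Next, $\|\partial_ty\|_{H^{-2}}\lesssim h^{-1}\|\xi\|_2$, and the operators $M$, $G$, $\partial_tG$ map $H^{-2}$ to $L^2\cap L^r$ with norm $O(h^{-2})$. By \eqref{n1}, the quantities in \eqref{e1}--\eqref{e3} are thus Lipschitz in $t$ with constant $h^{-C}$, uniformly in $W$. It is enough to control them at $h^{-C'}$ equally spaced times. The total probability of failure is $O(h^{-C'}e^{-p})$, and $p\ge h^{-17/20}$. \qed

\section{Application to the semiclassical limit}\label{s3}

\subsection{The approximate solution}
Because $g$ is transported by the classical flow, $G(t)$ almost preserves the solutions of \eqref{lin}.

\begin{lemm}\label{approx}
Let $W\in\W$, $y=U_W(t)\xi$ and $z=G(t)y$. Assume \eqref{e1}. Then $\|z\|_r\lesssim1$, and
\[
F=\big(ih\partial_t+\tfrac{h^2}2\Delta-SV_f-W\big)z
\]
satisfies $\|F\|_2\lesssim h\big(h+\|\nabla W\|_3\big)$.
\end{lemm}

\begin{proof}
Put $V'=SV_f+W$. Since $\partial_tg+v\cdot\nabla_xg=\nabla V_f\cdot\nabla_vg$, a direct computation gives $F=(2\pi h)^{3/2}\mathcal Ry$, where
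\[
\mathcal R=ih\Op(\nabla V_f\cdot\nabla_vg)+\tfrac{h^2}2\Op(\Delta_xg)-[V',\Op(g)].
\]
In the notation \eqref{ker}, $ihk_{\nabla_vg}=(x-x')k_g$. So the kernel of $\mathcal R$ is
\[
\big(\nabla V_f(x)\cdot(x-x')-V'(x)+V'(x')\big)k_g+\tfrac{h^2}2k_{\Delta_xg}.
\]
Write $x'=x-hs$. As $\rho_f$ is smooth and compactly supported, we have $\|\nabla^2SV_f\|_\infty\lesssim1$ and $\|\nabla(1-S)V_f\|_\infty\lesssim h$. The factor in front of $k_g$ is therefore at most
\[
Ch^2\la s\ra^2+h|s|\int_0^1|\nabla W(x-\theta hs)|\,d\theta .
\]

The spectrum of $V'$ lies in $\{|k|\le2K\}$, and $2hK<1$. Hence $\mathcal R=\mathcal R\chi(hD)$, and likewise $G=G\chi(hD)$. Both $z$ and $F$ are supported in $\{|x|\le R\}$, where $\la x-hs\ra\lesssim\la s\ra$. The rapid decay of $\check g$ then gives
\begin{align*}
|z(x)|&\lesssim\int\la s\ra^{-4}|My(x-hs)|\,ds,\\
|F(x)|&\lesssim h\int_0^1\!\!\int\la s\ra^{-4}\big(h+|\nabla W(x-\theta hs)|\big)|My(x-hs)|\,ds\,d\theta .
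\end{align*}
Since \eqref{e1} also controls $\|My\|_6$, the lemma follows from the inequalities of Minkowski and H\"older.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
Let $\Omega_h$ be the event of Proposition \ref{main}, and fix $\omega\in\Omega_h$. Let $\psi$ solve \eqref{SP}, and set
\[
\varrho=|\psi|^2-\rho_f,\qquad W=S\Gamma*\varrho,\qquad z=G(t)U_W(t)\xi,\qquad w=\psi-z .
\]
Then $W\in C([0,T];\cE)$ by \eqref{n1}, and $SV_f+W=SV$. The function $\eta(t)=\|w(t)\|_2$ is continuous, and $\eta(0)\le2h^{1-\eps}$.

Let $\Lambda$ be a large constant. Suppose that on $[0,T_*]\subset[0,T]$ we have
\begin{equation}\label{boot}
\|W(t)\|_\cE\le h^{1/2+\kappa},\qquad \eta(t)\le\Lambda h^{1-\eps}.
\end{equation}
If we freeze $W$ after time $T_*$, we obtain an element of $\W$. So Proposition \ref{main} applies on $[0,T_*]$, although $W$ depends on $\omega$. We decompose
\[
\varrho=(|z|^2-\rho_f)+2\operatorname{Re}(\bar zw)+|w|^2 .
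\]
Apply \eqref{e2} to the first term, \eqref{n2} and Lemma \ref{approx} to the second, and \eqref{n1} to the third. For $h$ small depending on $\Lambda$, this gives
\begin{align}
\|W\|_\cE=N_1(\varrho)&\le C\big(h^{1/2+7\eps/4}+\eta+h^{-1+7\eps/4}\eta^2\big)\le\tfrac12h^{1/2+\kappa},\label{b1}\\
N_2(\varrho)&\le C\big(h^{1-\eps}+\eta+\Lambda h^{\eps/4}\eta\big)\le 2C(h^{1-\eps}+\eta),\label{b2}
\end{align}
with $C$ independent of $\Lambda$.

The remainder solves
\[
\big(ih\partial_t+\tfrac{h^2}2\Delta-V\big)w=(V-SV)z-F .
\]
Since $V$ is real, the propagator of the left side is unitary. We also have $V-SV=(1-S)\Gamma*\varrho+(1-S)V_f$, and $\|(1-S)V_f\|_\ell\lesssim h^2$. Lemma \ref{approx} and \eqref{b2} now give
\[
\eta(t)\le\eta(0)+C\int_0^t\big(h+N_2(\varrho)\big)\,ds\le2h^{1-\eps}+C'\int_0^t(h^{1-\eps}+\eta)\,ds .
\]
By Gronwall's lemma, $\eta\le3e^{C'T}h^{1-\eps}$. We choose $\Lambda=6e^{C'T}$. Both bounds in \eqref{boot} are then improved by a factor $2$.

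At $t=0$ the function $z$ does not depend on $W$, so \eqref{b1} holds there without any assumption on $W$. Hence \eqref{boot} holds strictly at $t=0$, and by continuity it holds on $[0,T]$. Finally, $\Op(a)$ is uniformly bounded on $L^2$, so
\[
\la\Op(a)\psi,\psi\ra=\la\Op(a)z,z\ra+O(h^{1-\eps}).
\]
The theorem follows from \eqref{e3}. \qed

\section{Construction of exceptional states}\label{s4}

\subsection{A singular limit of classical solutions}
Theorem \ref{th1} reduces Theorem \ref{th2} to a statement about \eqref{VP}.

\begin{prop}\label{class}
There are solutions $f_n=g_n^2$ of \eqref{VP}, with $g_n$ smooth and supported in a fixed compact set for $|t|\le1$, such that $\rho_{f_n}(-1)$ is bounded in $L^\infty$ and $f_n(t)\rightharpoonup f(t)$ as measures for $0<|t|\le1$. The limit $f$ is a bounded function and does not solve \eqref{VP} on $(-1,1)$.
\end{prop}

\begin{proof}
Let $\vartheta\ne0$ be the square of a smooth real function supported in the ball $B(0,1/100)$ of $\R^3$. Let $\mathbf e_1,\mathbf e_2$ be the first two coordinate vectors. Let $\delta=n^{-3}$, and let $x_j$ run over the $n^3$ points of $n^{-1}\{1,\dots,n\}^3$. For $n$ large and a small $\mu>0$, set
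\begin{gather*}
\Psi(y,v)=\vartheta(y-\mathbf e_2)\vartheta(v-\mathbf e_1)+\vartheta(y+\mathbf e_2)\vartheta(v+\mathbf e_1),\\
f_n(0,x,v)=\mu\delta^{-2}\sum_j\Psi\Big(\frac{x-x_j}\delta,v\Big).
\end{gather*}
The terms have disjoint supports, so $f_n$ has a smooth square root. We call them clusters. For every ball $B_\lambda\subset\R^3$ of radius $\lambda$,
\begin{equation}\label{mass}
\int_{B_\lambda}\|f_n(0,x,\cdot)\|_{C^1}dx\lesssim\mu\min\big(1,\lambda^3m(\lambda)\big),\qquad m(\lambda)=1+\frac\delta{(\delta+\lambda)^3}.
\end{equation}
Constants in this proof do not depend on $n$ or $\mu$. We write $\rho=\rho_{f_n}$ and $E=-\nabla V_{f_n}$, and $(X,P)(t;x,v)$ for the characteristic issued from $(x,v)$ at time $0$. The symbol $[\cdot]$ denotes the H\"older seminorm of order $1/2$.

$\bullet$ \emph{Uniform bounds.} Following the dispersive method of Bardos--Degond \cite{BD}, we show that for $0<|t|\le1$,
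\begin{equation}\label{flow}
|P-v|+|\partial_vP-I|+|t^{-1}\partial_vX-I|+[t^{-1}\partial_vX]\lesssim\mu,
\end{equation}
where the seminorm is taken in $v$. We treat $t>0$. By continuity, we may assume that the left side is at most $1/2$ up to time $t$.

Then $v\mapsto X/t$ is a diffeomorphism of $\R^3$ with uniform $C^{1,1/2}$ bounds, and $|X-x|\le3t$ on the support of $f_n(0)$. Changing variables from $v$ to $X$ and using \eqref{mass}, we get
\begin{equation}\label{rho}
\|\rho(t)\|_\infty+t^{1/2}[\rho(t)]\lesssim\mu\,m(t).
\end{equation}
For $\lambda\ge t$, the mass of $\rho(t)$ in $B_\lambda$ is also bounded by a constant times the right side of \eqref{mass}. We split the Coulomb kernel at distance $t$ and use the Schauder estimate $[\nabla E]\lesssim[\rho]$. This gives
\begin{gather}
\|E(t)\|_\infty\lesssim\mu\Big(1+\frac\delta{(\delta+t)^2}\Big),\label{field}\\
\|\nabla E(t)\|_\infty+t^{1/2}[\nabla E(t)]\lesssim\mu\Big(m(t)+\int_t^1m(\lambda)\frac{d\lambda}\lambda\Big)=:\mu\,\alpha(t).\notag
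\end{gather}
We have $\int_0^1t\alpha(t)\,dt\lesssim\int_0^1tm(t)\,dt\lesssim1$ and $\int_0^1\|E\|_\infty dt\lesssim\mu$. The identities
\[
P-v=\int_0^tE\,ds,\qquad \partial_vP-I=\int_0^t\nabla E\,\partial_vX\,ds,\qquad \partial_vX-tI=\int_0^t(t-s)\nabla E\,\partial_vX\,ds
\]
now give \eqref{flow}. For $\mu$ small this closes the continuity argument.

$\bullet$ \emph{The limit is bounded.} By \eqref{field}, a subsequence of $f_n(t)$ converges weakly to some $f(t)$ for all $t\ne0$. The limit is weakly Lipschitz on each side of $0$, so $f(0\pm)$ exist. By \eqref{rho}, the densities are eventually bounded by $C\mu$ away from $t=0$. Thus the fields converge locally uniformly there, and $f$ solves \eqref{VP} on each side.

By \eqref{flow} and \eqref{mass}, the mass of $f(t)$ in a product of two balls of radius $\lambda$ is $O(\mu\lambda^3(\lambda+|t|)^3)$. Hence $f(0\pm)\le C\mu$. The limit field is log-Lipschitz, so on each side $f$ is transported by a flow preserving Lebesgue measure. Therefore $f(t)\le C\mu$ for all $t\ne0$.

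$\bullet$ \emph{The limit jumps.} Write $\tilde v=(v_2,v_1,0)$ and $\mathcal K=-\nabla\Gamma$. For $0<\tau\le1$, consider
\[
J_n(\tau)=\int v_1v_2\big(f_n(\tau)-f_n(-\tau)\big)=\int_{-\tau}^\tau\!\int E(t,X)\cdot\tilde P\,f_n(0)\,dxdv\,dt .
\]
The argument for \eqref{rho} shows that cluster $i$ has density $O(\mu\delta(\delta+|t|)^{-3})$, supported within $3(\delta+|t|)$ of $x_i$. Its field at a point $x'$ is thus $O(\mu\delta(\delta+|t|+|x'-x_i|)^{-2})$. The field exerted on cluster $j$ by all the others is consequently at most
\[
C\mu\delta\sum_{i\ne j}|x_i-x_j|^{-2}\lesssim\mu .
\]
These interactions contribute $O(\mu^2\tau)$ to $J_n(\tau)$.

Inside cluster $j$ we rescale by $t=\delta s$, $x=x_j+\delta y$, $X=x_j+\delta Y$. We obtain
\[
J_n(\tau)=\mu^2\delta\sum_j\int_{|s|\le\tau/\delta}Q_j(s)\,ds+O(\mu^2\tau),\qquad
Q_j(s)=\iint\mathcal K(Y-Y')\cdot\tilde P\;\Psi\Psi' ,
\]
where primes refer to a second particle $(y',v')$. The image of $\Psi\,dydv$ under $Y(s)$ has density $O(\la s\ra^{-3})$ and lies in a ball of radius $O(\la s\ra)$. So $|Q_j(s)|\lesssim\la s\ra^{-2}$.

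By \eqref{flow}, $Y=y+sv+O(\mu|s|)$ and $P=v+O(\mu)$. Split $\mathcal K$ into a Lipschitz part and a part with small $L^1$ norm. For fixed $s$, we see that as $\mu\to0$, uniformly in $j$ and $n$, $Q_j(s)$ tends to
\[
Q(s)=\frac12\iint\mathcal K(d+sb)\cdot\tilde b\;\Psi\Psi',\qquad d=y-y',\quad b=v-v' .
\]
Here we symmetrized in the two particles. Let $d_\perp$ be the component of $d$ orthogonal to $b$. Integration along the line gives the absolutely convergent integral
\[
I_0:=\int_\R Q(s)\,ds=\pm\frac1{4\pi}\iint\frac{d_\perp\cdot\tilde b}{|b|\,|d_\perp|^2}\,\Psi\Psi' .
\]
Pairs from the same term of $\Psi$ contribute $0$, as one sees by exchanging $y$ and $y'$. For the other pairs, up to a common sign, $d$ and $b$ are within $1/50$ of $2\mathbf e_2$ and $2\mathbf e_1$. Hence $d_\perp\cdot\tilde b>0$ for these pairs, and $I_0\ne0$.

There are $1/\delta$ clusters. By dominated convergence we can therefore fix $\mu,\tau_0>0$ such that
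\[
\liminf_n|J_n(\tau)|\ge\mu^2|I_0|/2\qquad\text{for all }0<\tau\le\tau_0 .
\]
So $t\mapsto\int v_1v_2f(t)$ has a jump at $0$. For a compactly supported distributional solution of \eqref{VP} with bounded density, this function has a bounded derivative. Thus $f$ is not a solution on $(-1,1)$.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}
Let $(a_j)$ be a dense sequence in $C_c^\infty(\R^6)$. Apply Theorem \ref{th1} with $g_0=g_n(-1)$ and $T=2$. For $h=h_n\le1/n$ small enough, with probability at least $3/4$ the solution with datum \eqref{data} satisfies
\[
\sup_{0\le t\le2}\Big|\la\Op(a_j)\psi(t),\psi(t)\ra-\int a_jf_n(t-1)\Big|\le\frac1n,\qquad 1\le j\le n .
\]
The Khinchin inequality gives $\E\|\psi_0^\omega\|_6^6\lesssim\int\rho_{f_n}(-1)^3\lesssim1$. Also $\E\|h^2\Delta\psi_0^\omega\|_2^2\to\int|v|^4f_n(-1)\lesssim1$ as $h\to0$. After decreasing $h_n$ if necessary, Markov's inequality shows that the bound (i) holds with probability at least $1/2$, with a constant independent of $n$.

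We choose $\psi_0^n=\psi_0^\omega$ with $\omega$ in both events. For $t\ne1$, the Wigner measure of $\psi^n(t)$ is then $f(t-1)$, where $f$ is given by Proposition \ref{class}. This proves (ii) and (iii). \qed

\end{document}
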